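\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,float}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{introthm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{exm}[prop]{Example}
\newtheorem{remark}[prop]{Remark}
\numberwithin{table}{section}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Om}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\id}[1]{\mathfrak{#1}}

\begin{document}

\title{On imaginary quadratic fields with an ideal class of prescribed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We bound the least absolute discriminant $\D(n)$ of an imaginary
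  quadratic field having an ideal class of order $n$. The classical
  constructions give bounds which are exponential in $n$. We prove that
  $\log\D(n)\ll\sqrt{n\log n\log\log n}$ for all $n\ge3$, that
  $\log\D(p)\ll\sqrt{p\log p}$ for all primes $p$, and that
  $\log\D(p)\ll\sqrt p$ for a positive proportion of the primes. In
  particular, for infinitely many fundamental discriminants $D<0$ the
  class number has a prime factor larger than $0.65(\log|D|)^2$. All
  the results are unconditional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nagell \cite{Nag} proved in 1922 that every positive integer divides the
class number of infinitely many imaginary quadratic fields. It is natural
to ask how far one has to go to find the first of them. Write $D_K$ for the
discriminant and $\Cl(K)$ for the class group of a number field $K$, and set
\[
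  \D(n):=\min\{|D_K| : K \text{ is imaginary quadratic and }
  \Cl(K) \text{ has an element of order } n\}.
\]
The class number formula gives $\D(n)\gg(n/\log n)^2$. The heuristics of
Cohen and Lenstra \cite{CL} suggest that $\D(n)=n^{2+o(1)}$; see
\cite{Sou07,HJKMP} for precise predictions about fields with a given class
number or class group.

The known upper bounds are very far from this. The usual way of producing
a class of order $n$ has three steps.
\begin{enumerate}[(I)]
\item Write down a quadratic integer whose norm is an $n$-th power $m^n$,
  so that it generates the $n$-th power of an ideal $\id a$.
\item Make sure that the field it generates is imaginary.
\item Show that no smaller power of $\id a$ is principal.
\end{enumerate}
This is the route taken in \cite{Nag,AC,GR,Cohn}. For instance, Cohn
\cite{Cohn} showed that $n$ divides the class number of
$\Q(\sqrt{1-2^{n+2}})$ whenever $n\neq4$. The counting results of Murty
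\cite{Mur} and Soundararajan \cite{Sou00}, in which $n$ is fixed, rest on
the same construction. As $m\ge2$, the numbers written down in Step (I) are
exponentially large in $n$. We know of no earlier estimate of the form
$\log\D(p)=o(p)$ for prime numbers $p$. The purpose of this article is to
prove that $\D(n)$ does grow subexponentially, and indeed that
$\log\D(n)\le n^{1/2+o(1)}$.

\subsection{Two relations instead of one}

We replace the single relation of Step (I) by two relations between two
ideals. The order of the class is then a $2\times2$ determinant, whose
entries only need to have size about $\sqrt n$.

\begin{introthm}\label{thm:construction}
  Let $u,v\ge2$ be coprime integers and let $a,b,c,d$ be positive
  integers. Set
  \begin{equation}\label{eq:Delta}
    n=ad+ac+bc,\qquad \Delta=(u^bv^d-u^a-v^c)^2-4u^av^c,
  \end{equation}
  and suppose that $\Delta<0$. Then the class group of $\Q(\sqrt\Delta)$
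  has an element of order $n$ in each of the following cases:
  \begin{enumerate}[(i)]
  \item $n$ is prime, $v=2$ and $3\mid u$;
  \item $\gcd(c,2n)=1$, $8n^2\mid u$, $v\equiv3\pmod8$, and
    $v^{\ell-1}\not\equiv1\pmod{\ell^2}$ for every odd prime $\ell\mid n$.
  \end{enumerate}
\end{introthm}

Two older ideas are combined here. Quadratic fields carrying two explicit
relations were introduced by Yamamoto, to obtain class groups containing
$(\Z/n\Z)^2$ in \cite{Yam70} and large regulators in \cite{Yam71}; the
symmetric shape of the discriminant that we use appears in Craig's work
\cite{Cra}. Reading off the order of a class from a $2\times2$ determinant
is the device by which Flynn \cite{Fly} and Lepr\'evost \cite{Lep} found
torsion points of order quadratic in $g$ on Jacobians of hyperelliptic
curves of genus $g$; see \cite{SS} for recent examples. Carrying out Step
(III) by means of power residues also goes back to \cite{Yam70}.

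\subsection{Two obstructions}

To deduce a bound for $\D(n)$ from Theorem~\ref{thm:construction}, we must
reach every $n$ while keeping $u$ and $v$ small. Two things stand in the way.

The first one is the sign of $\Delta$. It is negative precisely when the
square roots of $u^a$, $u^bv^d$ and $v^c$ are the sides of a triangle, which
is a very restrictive condition on the exponents. We deal with it in
\S\ref{section:sign}, by taking $u$ close to $v^{c/a}$. The resulting bound
is
\[
  \log|\Delta|\ll\sqrt{n\log u\log v}.
\]
Since $u$ will be as large as a power of $n$, it pays to take $v$ as small
as possible.

The second one is that we have no control on the square factors of
$\Delta$, so the order of our class cannot be read from the size of
$\Delta$. This is why case (ii) asks $v$ to have non-zero Fermat quotient at
every odd prime dividing $n$. In \S\ref{section:Fermat} we find such a $v$
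below a fixed power of $\log n$.

\subsection{Bounds for $\D(n)$}

Our main result is the following.

\begin{thmA}
  There is an absolute constant $C_0$ such that, for every $n\ge3$,
  \[
    \D(n)\le\exp\Big(C_0\sqrt{n\log n\log\log n}\Big).
  \]
\end{thmA}

For prime orders the second obstruction disappears, and we can take $v=2$.

\begin{thmB}
  As $p$ tends to infinity through the primes,
  \[
    \log\D(p)\le(1+o(1))\sqrt{(\log2)\,p\log p}.
  \]
\end{thmB}

For many primes we can also take $u=3$, which removes the last logarithm.

\begin{thmC}
  The primes $p$ satisfying
  \[
    \D(p)\le36\exp\Big(\sqrt{2(\log2)(\log3)\,p}\Big)
  \]
  have positive lower density among all primes. In particular, there are
  infinitely many imaginary quadratic fields $K$ whose class number has a
  prime factor larger than $0.65(\log|D_K|)^2$.
\end{thmC}

These results fall well short of the polynomial bound predicted by the
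heuristics, which remains open. Remark~\ref{rem:limit} explains why
Theorem~C is, up to the constants, the limit of our argument.

\subsection*{Notation}
\begin{itemize}
\item The letters $\ell$, $p$ and $r$ stand for prime numbers.
\item If $K$ is an imaginary quadratic field, $\Om_K$ is its ring of
  integers, and a bar denotes complex conjugation of elements or ideals.
\item $\varphi$ is Euler's function, and $\omega(m)$ is the number of
  distinct primes dividing $m$.
\item All constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute.
\end{itemize}

\section{The field attached to a triple}\label{section:field}

Throughout this section $u,v,a,b,c,d,n$ and $\Delta<0$ are as in
Theorem~\ref{thm:construction}, and $K=\Q(\sqrt\Delta)$. Set
\begin{equation}\label{eq:ABC}
  A:=u^a,\qquad B:=u^bv^d,\qquad C:=v^c,
\end{equation}
so that $\Delta=(B-A-C)^2-4AC=A^2+B^2+C^2-2AB-2BC-2CA$.

\subsection{Construction of the ideals}

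Let $\theta\in\Om_K$ be a root of
\[
  f(T)=T^2-(B-A-C)T+AC.
\]
The order $\Z[\theta]$ has discriminant $\Delta$, hence
\begin{equation}\label{eq:size}
  |D_K|\le|\Delta|\le4AC.
\end{equation}
The norms of $\theta$ and $\theta+A$ are
\begin{equation}\label{eq:norms}
  \theta\bar\theta=AC=u^av^c,\qquad
  (\theta+A)(\bar\theta+A)=f(-A)=AB=u^{a+b}v^d.
\end{equation}

\begin{lemma}\label{lemma:split}
  Every prime $r\mid uv$ splits in $K$, and $\theta$ belongs to exactly one
  of the two prime ideals above $r$.
\end{lemma}

\begin{proof}
  If $r\mid u$ then $f(T)\equiv T(T+C)\pmod r$ and $r\nmid C$. If $r\mid v$
  then $f(T)\equiv T(T+A)\pmod r$ and $r\nmid A$. In both cases Hensel's
  lemma gives two roots of $f$ in $\Z_r$, exactly one of which is a unit.
\end{proof}

For $r\mid uv$, let $\id p_r$ be the prime ideal above $r$ containing
$\theta$, and define
\[
  \id u:=\prod_{r\mid u}\id p_r^{\ord_r(u)},\qquad
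  \id v:=\prod_{r\mid v}\id p_r^{\ord_r(v)}.
\]
Then $\id u\bar{\id u}=(u)$, $\id v\bar{\id v}=(v)$ and
$\Om_K/\bar{\id u}\simeq\Z/u\Z$.

\subsection{The relations}

\begin{prop}\label{prop:relations}
  We have $(\theta)=\id u^a\id v^c$ and
  $(\theta+A)=\id u^{a+b}\bar{\id v}^{\,d}$.
\end{prop}

\begin{proof}
  By \eqref{eq:norms}, both ideals are supported above $uv$. Since $\theta$
  lies in none of the ideals $\bar{\id p}_r$, its valuation at $\id p_r$ is
  $\ord_r(u^av^c)$. This proves the first equality.

  If $r\mid u$ then $\theta+A\equiv\theta\not\equiv0\pmod{\bar{\id p}_r}$,
  so the valuation of $\theta+A$ at $\id p_r$ is $\ord_r(u^{a+b})$. If
  $r\mid v$ then $\theta+A\equiv A\not\equiv0\pmod{\id p_r}$, so its
  valuation at $\bar{\id p}_r$ is $\ord_r(v^d)$. This proves the second one.
\end{proof}

\begin{prop}\label{prop:generator}
  The element $\gamma:=\theta^d(\theta+A)^cv^{-cd}$ generates the ideal
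  $\id u^n$, and
  \[
    \gamma\equiv(-1)^{c+d}v^{c^2}\pmod{\bar{\id u}}.
  \]
\end{prop}

\begin{proof}
  By Proposition~\ref{prop:relations},
  \[
    (\gamma)=\id u^{ad+(a+b)c}\,(\id v\bar{\id v})^{cd}\,(v)^{-cd}=\id u^n.
  \]
  The ideal $\bar{\id u}$ contains $\bar\theta$, $A$ and $B$. Since
  $\theta=B-A-C-\bar\theta$, both $\theta$ and $\theta+A$ are congruent to
  $-C=-v^c$ modulo $\bar{\id u}$. As $v$ is invertible modulo
  $\bar{\id u}$, we get $\gamma\equiv(-v^c)^{c+d}v^{-cd}$.
\end{proof}

\subsection{The order of the class}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
  In both cases $uv$ is even, so $2$ splits in $K$ by
  Lemma~\ref{lemma:split}. In particular $D_K\equiv1\pmod8$ and
  $\Om_K^\times=\{\pm1\}$.

  (i) By Proposition~\ref{prop:relations}, the subgroup of $\Cl(K)$
  generated by $\id u$ and $\id v$ is a quotient of
  $\Z^2/\langle(a,c),(a+b,-d)\rangle$, a group of prime order $n$. So it is
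  enough to see that $\id v$ is not principal. If it were, the equation
  $x^2+|D_K|y^2=8$ would have an integral solution, forcing $D_K=-7$. But
  $3$ is inert in $\Q(\sqrt{-7})$, whereas it splits in $K$ because
  $3\mid u$.

  (ii) By Proposition~\ref{prop:generator}, the order of $\id u$ in $\Cl(K)$
  divides $n$. Suppose that it divides $n/\ell$ for some prime $\ell\mid n$.
  Then $\gamma=\pm\delta^\ell$ with $\delta\in\Om_K$. Reducing modulo
  $\bar{\id u}$, we find an integer $x$, necessarily prime to $u$, such that
  \[
    v^{c^2}\equiv\pm x^\ell\pmod u.
  \]
  If $\ell=2$ this is impossible modulo $8$, since $c$ is odd and so
  $v^{c^2}\equiv3\pmod 8$. If $\ell$ is odd, we reduce modulo $\ell^2$ and
  raise to the power $\ell-1$, obtaining
  $(v^{\ell-1})^{c^2}\equiv1\pmod{\ell^2}$. By hypothesis $v^{\ell-1}$ has
  order $\ell$ modulo $\ell^2$, so $\ell\mid c$. This contradicts
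  $\gcd(c,n)=1$.
\end{proof}

\begin{exm}
  Table~\ref{table:examples} lists some instances of case (i), with $u=3$.
  In the last row $|\Delta|$ has $12$ digits, while the number $2^{459}-1$
  supplied by \cite{Cohn} for the same $n$ has $139$.
  \begin{table}[H]
    \begin{tabular}{|c|c|r|r|}
      \hline
      $(a,b,c,d)$ & $(A,B,C)$ & $\Delta$ & $n$\\
      \hline\hline
      $(2,1,3,1)$ & $(9,6,8)$ & $-167$ & $11$\\ \hline
      $(2,1,3,2)$ & $(9,12,8)$ & $-263$ & $13$\\ \hline
      $(3,1,5,3)$ & $(27,24,32)$ & $-2231$ & $29$\\ \hline
      $(3,2,5,2)$ & $(27,36,32)$ & $-2927$ & $31$\\ \hline
      $(12,7,19,8)$ & $(531441,559872,524288)$ & $-868638391583$ & $457$\\ \hline
    \end{tabular}
    \caption{Fields $\Q(\sqrt\Delta)$ with an ideal class of order $n$.}
    \label{table:examples}
  \end{table}
\end{exm}

\section{The sign of the discriminant}\label{section:sign}

We now start from $n$ and look for parameters with $\Delta<0$. With the
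notation \eqref{eq:ABC} we have
$\Delta=\big(B-(\sqrt A+\sqrt C)^2\big)\big(B-(\sqrt A-\sqrt C)^2\big)$, so
\begin{equation}\label{eq:triangle}
  \Delta<0\quad\Longleftrightarrow\quad
  |\sqrt A-\sqrt C|<\sqrt B<\sqrt A+\sqrt C.
\end{equation}

Let $a$ and $c$ be coprime positive integers with $a\nmid n$. There is a
unique pair of integers $(b,d)$ such that
\begin{equation}\label{eq:bd}
  n=ad+ac+bc,\qquad 1\le b\le a-1,
\end{equation}
the first of them being determined by $bc\equiv n\pmod a$. The next result
shows that if $2ac$ is only slightly larger than $n$, then the remaining
conditions can be met by choosing $u$ in a short interval.

\begin{prop}\label{prop:sign}
  Let $a$ and $c$ be coprime positive integers with $a\nmid n$, and let
  $(b,d)$ be given by \eqref{eq:bd}. Set
  \[
    \lambda:=\frac ca,\qquad \varepsilon:=2c-\frac na,
  \]
  and suppose that $0\le\varepsilon\le E<\lambda$ for some real number $E$.
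  Then $d\ge1$. Moreover, if $u,v\ge2$ are integers satisfying
  \begin{equation}\label{eq:window}
    v^\lambda\le u\le v^\lambda+\frac{v^{\lambda-E/2}}a,
  \end{equation}
  then the number $\Delta$ of \eqref{eq:Delta} satisfies
  $-12v^{2c}<\Delta<0$.
\end{prop}

\begin{proof}
  From \eqref{eq:bd} we get
  \[
    d=\frac na-c-\lambda b=\lambda(a-b)-\varepsilon\ge\lambda-E>0.
  \]
  Write $u=v^\lambda e^\eta$. By \eqref{eq:window},
  $0\le a\eta\le v^{-E/2}\le1$. Since $\lambda a=c$ and
  $\lambda b+d=c-\varepsilon$, we have
  \[
    \frac AC=e^{a\eta},\qquad \frac BC=v^{-\varepsilon}e^{b\eta}.
  \]
  In particular $B\le A$, which gives the second inequality in
  \eqref{eq:triangle}. For the first one, we use that $e^{x/2}-1<x$ for
  $0<x\le1$. Taking $x=v^{-E/2}$,
  \[
    0\le\sqrt{A/C}-1\le e^{x/2}-1<v^{-E/2}\le\sqrt{B/C}.
  \]
  Hence $\Delta<0$, and $|\Delta|\le4AC\le4eC^2<12v^{2c}$.
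\end{proof}

For case (ii) of Theorem~\ref{thm:construction} we also need $c$ to be prime
to $2n$. We achieve this by sieving along a line which is almost tangent to
the hyperbola $2ac=n$.

\begin{lemma}\label{lemma:ac}
  Let $n$ be sufficiently large, and let $\Lambda$ be a power of $2$ with
  $2\le\Lambda\le(\log n)^2$. Then there are coprime positive integers $a$
  and $c$ such that $a\le n$, $a\nmid n$, $\gcd(c,2n)=1$ and
  \[
    0\le2c-\frac na\le8,\qquad \frac ca\ge\Lambda-1,\qquad
    c\ll\sqrt{n\Lambda}.
  \]
\end{lemma}

\begin{proof}
  All estimates below are uniform in $\Lambda$. Let
  $a_0=\lfloor\sqrt{n/(2\Lambda)}\rfloor=n^{1/2+o(1)}$, and let $c_0$ be the
  least odd integer with $c_0\ge n/(2a_0)+1$. Thus
  $\varepsilon_0:=2c_0-n/a_0$ lies in $[2,6)$. For an integer
  $1\le s\le n^{1/8}$, put
  \[
    a=a_0+s,\qquad c=c_0-\Lambda s.
  \]
  Since $n/(a_0a)=2\Lambda(1+O(s/a_0))$, we have
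  \[
    2c-\frac na=\varepsilon_0+s\Big(\frac n{a_0a}-2\Lambda\Big)
    =\varepsilon_0+O\Big(\frac{\Lambda s^2}{a_0}\Big)=\varepsilon_0+o(1).
  \]
  It follows that $c/a=n/(2a^2)+O(1/a)=\Lambda+o(1)$. Also $a\le n$ and
  $0<c\le c_0\ll\sqrt{n\Lambda}$. So all the stated inequalities hold for
  every $s$, and $c$ is always odd.

  The integer $M:=\Lambda a+c$ does not depend on $s$, and $1\le M\le n$. A
  common divisor of $a$ and $c$ divides $M$, so it remains to find $s$ with
  $\gcd(c,nM)=1$ and $a\nmid n$. As $\Lambda$ is a power of $2$, each odd
  prime divides $c$ for exactly one residue class of $s$. By
  inclusion-exclusion, the number of $s$ with $\gcd(c,nM)=1$ is at least
  \[
    \lfloor n^{1/8}\rfloor\frac{\varphi(nM)}{nM}-2^{\omega(nM)}
    =n^{1/8+o(1)}.
  \]
  Since $n$ has only $n^{o(1)}$ divisors, one of these values of $s$ has
  $a\nmid n$.
\end{proof}

\section{Some results on Fermat quotients}\label{section:Fermat}

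Lenstra \cite{Len} proved that for each odd prime $\ell$ there is a prime
$v\ll(\log\ell)^2$ with $v^{\ell-1}\not\equiv1\pmod{\ell^2}$. We need a
single $v$ which works for all odd primes dividing $n$. To find it, we treat
the large primes by Lenstra's counting of products, and the small ones by a
sieve. Let us state the fundamental lemma of sieve theory in dimension $2$
(see \cite[Lemma 6.3]{IK}).

\begin{thm}\label{thm:sieve}
  For every $L\ge1$ there is a positive integer $t$ with the following
  property. Let $z\ge2$, let $P$ be a product of distinct primes smaller than
  $z$, and let $g$ be a multiplicative function on the divisors of $P$ such
  that $0\le g(\ell)<1$ for $\ell\mid P$ and
  \[
    \prod_{\ell\mid P,\ w\le\ell<w'}(1-g(\ell))^{-1}\le
    L\Big(\frac{\log w'}{\log w}\Big)^2\qquad\text{for all }2\le w<w'.
  \]
  Then there are real numbers $\xi_m$, indexed by the divisors $m$ of $P$
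  and vanishing for $m>z^t$, such that $|\xi_m|\le1$,
  $\sum_{m\mid k}\xi_m\le0$ for every divisor $k>1$ of $P$, and
  \[
    \sum_{m\mid P}\xi_mg(m)\ge\frac12\prod_{\ell\mid P}(1-g(\ell)).
  \]
\end{thm}

\begin{prop}\label{prop:base}
  There is an absolute constant $\kappa$ such that, for every sufficiently
  large $n$, some positive integer $v\le(\log n)^\kappa$ satisfies
  $v\equiv3\pmod8$, $\gcd(v,n)=1$, and
  $v^{\ell-1}\not\equiv1\pmod{\ell^2}$ for all odd primes $\ell\mid n$.
\end{prop}

\begin{proof}
  For an odd prime $\ell$, let
  \[
    W_\ell:=\{x\in\Z: x^{\ell-1}\equiv1\ (\mathrm{mod}\ \ell^2)\},\qquad
    \Omega_\ell:=W_\ell\cup\ell\Z.
  \]
  The set $W_\ell$ is closed under multiplication and consists of $\ell-1$
  classes modulo $\ell^2$, while $\Omega_\ell$ consists of $2\ell-1$ classes.
  We must find $v\equiv3\pmod8$ outside $\Omega_\ell$ for all odd
  $\ell\mid n$.

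  \vspace{5pt}
  (1) Small primes. Set $z=(\log n)^8$, let $P$ be the product of the odd
  primes smaller than $z$, and let $g(\ell)=(2\ell-1)/\ell^2$. Since
  $1-g(\ell)=(1-1/\ell)^2$, Mertens' theorem shows that
  Theorem~\ref{thm:sieve} applies with an absolute $L$, hence with an
  absolute $t$. Put $s=3t+8$ and $y=z^s$, and let
  \[
    S:=\{1\le v\le y:\ v\equiv3\ (\mathrm{mod}\ 8)\text{ and }
    v\notin\Omega_\ell\text{ for all }\ell\mid P\}.
  \]
  For $m\mid P$, the integers $v\equiv3\pmod8$ lying in $\Omega_\ell$ for all
  $\ell\mid m$ form $g(m)m^2$ classes modulo $8m^2$. So the number of them in
  $[1,y]$ differs from $g(m)y/8$ by at most $m^2$. Therefore
  \begin{equation}\label{eq:S}
    \#S\ge\frac y8\sum_{m\mid P}\xi_mg(m)-\sum_{m\le z^t}m^2
    \ge\frac y{16}\prod_{\ell\mid P}\Big(1-\frac1\ell\Big)^2-z^{3t}
    \gg\frac y{(\log z)^2}.
  \end{equation}
  An element of $S$ has no prime factor smaller than $z$, so it has at most
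  $s$ prime factors, counted with multiplicity.

  \vspace{5pt}
  (2) Large primes. Let $\ell\ge z$ be a prime dividing $n$. We claim that
  \begin{equation}\label{eq:W}
    \#(S\cap W_\ell)\le2y/z.
  \end{equation}
  Let $k\ge1$ be the least integer with $y^k\ge\ell^2$. Note that
  $k\le\log n$ for large $n$. A product of $k$ elements of $S\cap W_\ell$
  lies in $W_\ell\cap[1,y^k]$, a set with at most $2y^k/\ell$ elements. Such
  a product has at most $sk$ prime factors, so it arises from at most
  $k^{sk}$ ordered $k$-tuples. Taking $k$-th roots,
  \[
    \#(S\cap W_\ell)\le2k^s\,y\,\ell^{-1/k}.
  \]
  If $k=1$, this gives \eqref{eq:W}. If $k\ge2$, then
  $\ell>y^{(k-1)/2}\ge y^{k/4}$ and $k^s\le(\log n)^s=y^{1/8}$. So the right
  hand side is at most $2y^{7/8}$, which is at most $2y/z$ because $s\ge8$.
  The claim follows.

  \vspace{5pt}
  At most $y/z$ elements of $S$ are divisible by a given $\ell\ge z$, and at
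  most $\log n$ such primes divide $n$. By \eqref{eq:W}, the sets
  $\Omega_\ell$ for these primes contain altogether at most $3y(\log n)^{-7}$
  elements of $S$. By \eqref{eq:S} this is less than $\#S$ for large $n$. Any
  remaining element of $S$ has the required properties, with $\kappa=8s$.
\end{proof}

\section{The least discriminant}

\subsection{Arbitrary orders}

\begin{thmA}
  There is an absolute constant $C_0$ such that, for every $n\ge3$,
  \[
    \D(n)\le\exp\Big(C_0\sqrt{n\log n\log\log n}\Big).
  \]
\end{thmA}

\begin{proof}
  Since $\D(n)\le\D(kn)$ for all $k\ge1$, we may assume that $n$ is large.
  Let $v\ge3$ be given by Proposition~\ref{prop:base}, so that
  $\log v\ll\log\log n$. Let $\Lambda$ be the least power of $2$ such that
  \[
    v^{\Lambda-6}\ge8n^3.
  \]
  Then $\log n\le\Lambda\log v\ll\log n$. In particular
  $16\le\Lambda\le(\log n)^2$ for large $n$.

  Let $a$ and $c$ be given by Lemma~\ref{lemma:ac}, and let $(b,d)$ be given
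  by \eqref{eq:bd}. Since $\lambda=c/a\ge\Lambda-1>8$,
  Proposition~\ref{prop:sign} applies with $E=8$. The interval
  \eqref{eq:window} has length
  \[
    \frac{v^{\lambda-4}}a\ge\frac{v^{\Lambda-5}}n\ge8n^2v,
  \]
  so it contains an integer $u\equiv8n^2\pmod{8n^2v}$. This integer is
  divisible by $8n^2$, and it is prime to $v$ because $\gcd(v,2n)=1$. By
  Proposition~\ref{prop:sign}, $d\ge1$ and $-12v^{2c}<\Delta<0$. Hence all
  the hypotheses of Theorem~\ref{thm:construction}(ii) are satisfied. By
  \eqref{eq:size},
  \[
    \log\D(n)\le2c\log v+\log12\ll\sqrt{n\,(\Lambda\log v)\log v}
    \ll\sqrt{n\log n\log\log n}.\qedhere
  \]
\end{proof}

\subsection{Prime orders}

\begin{thmB}
  As $p$ tends to infinity through the primes,
  \[
    \log\D(p)\le(1+o(1))\sqrt{(\log2)\,p\log p}.
  \]
\end{thmB}

\begin{proof}
  Let $p$ be large, set $\Lambda=6+\log p/(2\log2)$, and let $a$ be the
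  largest prime not exceeding $\sqrt{p/(2\Lambda)}$. Then $a\nmid p$, and
  $a\sim\sqrt{p/(2\Lambda)}$ by the prime number theorem. Let $c$ be one of
  the integers $\lceil p/(2a)\rceil$ and $\lceil p/(2a)\rceil+1$ which is not
  divisible by $a$. Then
  \[
    0\le2c-\frac pa\le4,\qquad \lambda=\frac ca\ge\frac p{2a^2}\ge\Lambda>4.
  \]
  So Proposition~\ref{prop:sign} applies with $n=p$, $E=4$ and $v=2$. The
  interval \eqref{eq:window} has length $2^{\lambda-2}/a\ge16\sqrt p/a\ge16$,
  hence it contains an integer $u\equiv3\pmod6$. By
  Theorem~\ref{thm:construction}(i) and \eqref{eq:size},
  $\D(p)\le12\cdot4^c$. Finally,
  \[
    2c\log2\sim\frac pa\log2\sim\sqrt{2p\Lambda}\,\log2
    \sim\sqrt{(\log2)\,p\log p}.\qedhere
  \]
\end{proof}

\subsection{The bases $2$ and $3$}

When $u$ and $v$ are both fixed, the sign of $\Delta$ has to be controlled
through the exponents alone. Set $\mu=\log3/\log2=1.58\ldots$, and consider
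the intervals
\[
  I_a:=[\,2\mu a^2-3a,\ 2\mu a^2-a\,],\qquad a\ge2.
\]
They are pairwise disjoint, and all the elements of $I_a$ exceed $a$.

\begin{prop}\label{prop:fixed}
  Let $a\ge2$ and $c=\lfloor\mu a\rfloor$, and suppose that $\gcd(a,c)=1$. If
  $p\in I_a$ is a prime with $p\not\equiv-c\pmod a$, then
  \[
    \D(p)\le4\cdot9^a\le36\exp\Big(\sqrt{2(\log2)(\log3)\,p}\Big).
  \]
\end{prop}

\begin{proof}
  Take $u=3$, $v=2$ and $n=p$, and let $(b,d)$ be given by \eqref{eq:bd}. The
  condition $p\not\equiv-c\pmod a$ says that $b\le a-2$. Write
  $c=\mu a-\sigma$ and $p=2\mu a^2-\tau a$, with $0<\sigma<1$ and
  $1\le\tau\le3$. Then
  \[
    d=\frac{p-c(a+b)}a=\mu(a-b)+\rho,\qquad\text{where }
    \rho:=\sigma\Big(1+\frac ba\Big)-\tau\in(-3,1).
  \]
  In particular $d>2\mu-3>0$. Since $C/A=2^{-\sigma}$ and $B/A=2^\rho$, we
  have
  \[
    0<1-\sqrt{C/A}<1-2^{-1/2}<2^{-3/2}<\sqrt{B/A}<2^{1/2}<1+\sqrt{C/A}.
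  \]
  So $\Delta<0$ by \eqref{eq:triangle}. By
  Theorem~\ref{thm:construction}(i) and \eqref{eq:size},
  $\D(p)\le4AC\le4\cdot9^a$. For the last inequality of the statement, note
  that $p\ge2\mu a^2-3a\ge2\mu(a-1)^2$, so that $a\le1+\sqrt{p/(2\mu)}$.
\end{proof}

To count the primes covered by Proposition~\ref{prop:fixed} we use two
classical results.
\begin{itemize}
\item (Watson \cite{Wat}.) For every irrational $\mu>0$, the positive
  integers $a$ with $\gcd(a,\lfloor\mu a\rfloor)=1$ have natural density
  $6/\pi^2$.
\item (Primes in almost all short intervals; see \cite{SV}, which relies on
  \cite{Hux}.) Let $H=X^{1/4}$. As $X\to\infty$, the interval $(x,x+H]$
  contains at least $H/(2\log X)$ primes for all $x\in[X,2X]$ outside a set
  of measure $o(X)$.
\end{itemize}

\begin{thmC}
  The primes $p$ satisfying
  \[
    \D(p)\le36\exp\Big(\sqrt{2(\log2)(\log3)\,p}\Big)
  \]
  have positive lower density among all primes. In particular, there are
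  infinitely many imaginary quadratic fields $K$ whose class number has a
  prime factor larger than $0.65(\log|D_K|)^2$.
\end{thmC}

\begin{proof}
  Let $X$ be large, and let $U$ be the union of the intervals
  $I_a\subset[X,2X]$ with $\gcd(a,\lfloor\mu a\rfloor)=1$. Each of them has
  length $2a\gg\sqrt X$. Their number is $O(\sqrt X)$, and it is $\gg\sqrt X$
  by Watson's theorem. Hence the set of $x$ such that $(x,x+H]\subset U$ has
  measure $\gg X$. This remains true after removing the exceptional set of
  measure $o(X)$ in the second result above. A given prime lies in $(x,x+H]$
  for a set of $x$ of measure $H$, so integrating over $x$ shows that $U$
  contains $\gg X/\log X$ primes.

  The congruence condition of Proposition~\ref{prop:fixed} excludes at most
  three integers from each $I_a$, hence $O(\sqrt X)$ in total. So
  $\gg X/\log X$ primes in $[X,2X]$ satisfy the stated bound, which proves
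  the first assertion. The second one follows because
  $1/(2(\log2)(\log3))=0.656\ldots>0.65$.
\end{proof}

\begin{remark}\label{rem:limit}
  If $\Delta<0$, then \eqref{eq:triangle} gives $B<2(A+C)\le2AC$. So each of
  $a,b,c,d$ is at most $\log(2AC)/\log2$, and $n\ll(\log AC)^2$. Thus no
  choice of parameters in Theorem~\ref{thm:construction} makes the bound
  \eqref{eq:size} as small as $\exp(o(\sqrt n))$. To go further with these
  fields, one would have to show that $\Delta$ has a very large square
  factor.
\end{remark}

\end{document}
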